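\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[a4paper,total={6.2in,8.8in}]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\nrm}[1]{\|#1\|}
\newcommand{\av}{\bm a}
\newcommand{\bv}{\bm b}
\newcommand{\ev}{\bm e}
\newcommand{\fv}{\bm f}
\newcommand{\vv}{\bm v}
\newcommand{\xv}{\bm x}
\newcommand{\zv}{\bm z}
\DeclareMathOperator{\Ev}{Ev}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title{Two-resistor synthesis of positive-real functions\\ without transformers and with optimal size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Positive-real rational functions describe the impedances of passive electrical and mechanical networks.
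The Bott--Duffin procedure realizes each of them without transformers, but its number of elements grows exponentially with the degree $n$.
We give a transformerless synthesis that uses two resistors and $O(n+\log^2\kappa)$ inductors and capacitors.
Here $\kappa$ is the ratio of the largest to the smallest modulus among the poles and zeros, after those at $0$ and $\infty$ have been extracted.
The size is therefore linear in the degree whenever $\kappa\le 2^{O(\sqrt n)}$.
Two resistors are known to be necessary, and we prove that the bound $n+\log^2\kappa$ has the optimal order for every fixed number of resistors.
\end{abstract}

\section{Introduction}

The synthesis of passive networks with a prescribed impedance is one of the oldest realization problems in systems theory.
Brune \cite{Brune} showed that the impedances of networks of resistors, inductors, capacitors and transformers are exactly the positive-real rational functions.
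Bott and Duffin \cite{BD} then showed that transformers are never needed.
The transformerless problem has gained new relevance through the inerter \cite{Smith}, which turns every resistor--inductor--capacitor (RLC) network into a mechanical network of dampers, springs and inerters.

This paper concerns the number of elements in such a realization.
With transformers, $O(n)$ elements suffice for a function of degree $n$, whereas the Bott--Duffin network can have of order $2^{n/2}$ elements.
The simplifications of Reza \cite{Reza}, Pantell \cite{Pantell}, and Fialkow and Gerst \cite{FG} save a constant factor.
Miyata's method \cite{Miyata} is more economical, but it requires a sign condition on the coefficients of the real part.

How many elements are really needed is a long-standing question; see Kalman \cite{Kalman} and Hughes \cite{Hughes17}, who noted in 2017 that the general algorithms had not improved since the 1950s.
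Precise answers are known in low degree.
Hughes and Smith \cite{HS} proved that the Bott--Duffin networks are minimal among series-parallel networks for biquadratic minimum functions.
Hughes \cite{Hughes17} showed that, with arbitrary topology, these functions need two resistors and almost all of them need five reactive elements.
Bicubic functions are studied in \cite{Hughes18}.

In this work we determine, up to a constant factor and in every degree, the worst-case size of a realization with a bounded number of resistors.
Besides $n$, the answer involves the spread $\kappa$ of the poles and zeros, defined in Section~\ref{sec:problem}.
After reviewing the classical methods in Section~\ref{sec:classical}, we construct in Section~\ref{sec:method} a network with two resistors and $O(n+\log^2\kappa)$ reactive elements.
The main step removes the transformers from a Darlington network by placing a long all-pass filter in front of its resistor.
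Section~\ref{sec:lower} shows that the term $\log^2\kappa$ cannot be avoided with any fixed number of resistors.
Section~\ref{sec:discussion} discusses the scope of these results, and the longer proofs are in the appendices.

\paragraph{Notation}
Vectors are written in boldface, and $\nrm{\cdot}$ is the Euclidean or the operator norm.
For a rational function $F$ we put $F_*(s)=F(-s)$ and $\Ev F=(F+F_*)/2$.
A real polynomial is \emph{Hurwitz} if all its roots have negative real part.
Constants in $O(\cdot)$ are absolute.

\section{The transformerless synthesis problem}\label{sec:problem}

An \emph{RLC network} is a finite connected multigraph with two terminals.
Each edge $e$ has an admittance $y_e(s)$ equal to $w$ (a resistor), $ws$ (a capacitor) or $w/s$ (an inductor), for some $w>0$.
Inductors and capacitors are called \emph{reactive}.
For real $s>0$, Dirichlet's principle gives the admittance of the network as
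\begin{equation}\label{eq:dirichlet}
Y(s)=\min_{\phi}\ \sum_{e=\{i,j\}}y_e(s)\,(\phi_i-\phi_j)^2 ,
\end{equation}
where $\phi$ ranges over the node potentials with values $\pm\frac12$ at the terminals.
The function $Y$ is rational, and $Z=1/Y$ is the \emph{impedance}.

\paragraph{Positive-real functions}
A real rational function $Z$ is \emph{positive-real} if it is analytic with $\re Z\ge0$ in the half-plane $\re s>0$.
Its degree is the larger of the degrees of its coprime numerator and denominator.
We use the standard properties of these functions, as found in \cite{Guillemin}.

A pole of $Z$ or $1/Z$ at $0$ or $\infty$ can be subtracted at the cost of one series or shunt reactive element.
This leaves a positive-real function whose degree is smaller by one.
After at most $n$ such steps, either nothing is left or the remainder is reduced in the following sense.

\begin{definition}
A positive-real function $Z$ is \emph{reduced} if $Z(0)$ and $Z(\infty)$ are finite and nonzero.
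Its \emph{spread} $\kappa$ is the ratio of the largest to the smallest modulus among its poles and zeros, with $\kappa=1$ for a constant.
For a general positive-real function, the spread is that of its reduced remainder, or $1$ if nothing remains.
\end{definition}

The spread puts no restriction on the distance of the poles from the imaginary axis, on their multiplicities, or on the zeros of $\re Z(i\omega)$.
A reduced function has the representation
\begin{equation}\label{eq:herglotz}
Z(s)=\int_\R\frac{s}{s^2+\omega^2}\,d\mu(\omega),\qquad \re s>0 .
\end{equation}
The even positive measure $\mu$ has density $\Ev Z(i\omega)/\pi$, together with atoms at the imaginary poles of $Z$.

\section{Classical methods for realizing positive-real functions}\label{sec:classical}

Two classical constructions explain where the difficulty lies.
The Bott--Duffin procedure rests on Richards' theorem \cite{Richards}: for $k>0$, the function
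\[
R(s)=\frac{kZ(s)-sZ(k)}{kZ(k)-sZ(s)}
\]
is again positive-real.
Solving for $Z$ gives
\[
\frac{Z(s)}{Z(k)}=\Big(\frac sk+\frac1{R(s)}\Big)^{-1}+\Big(\frac ks+R(s)\Big)^{-1}.
\]
After a preliminary reduction of $Z$, one can choose $k$ so that a resonator can be extracted from $R$.
The degree then drops by two, but two networks remain to be built.
This doubling causes the exponential size.

Darlington's method \cite{Darlington} realizes an admittance by a lossless two-port whose second port is closed by a unit resistor.
With port voltages $\vv=(v_1,v_2)$, the two-ports that we need have the energy form
\begin{equation}\label{eq:modes}
y(s;\vv)=s\,(C_1v_1^2+C_2v_2^2)+\sum_k(a_kv_1+b_kv_2)^2\,\frac{s}{s^2+\omega_k^2}.
\end{equation}
The admittance seen at the first port is
\begin{equation}\label{eq:terminate}
Y(s)=\min_{v_2}\big[\,y(s;1,v_2)+v_2^2\,\big],\qquad s>0 .
\end{equation}
We call the summands in \eqref{eq:modes} \emph{modes}.
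Darlington's method needs only $O(n)$ of them, but the $k$th mode contains a transformer of ratio $a_k:b_k$.

\paragraph{The no-gain property}
These transformers cannot in general be removed while the two-port is kept fixed.
For real $s>0$ an RLC network behaves as a network of resistors.
Hence no branch voltage exceeds the source voltage, and no branch current exceeds the source current \cite{Talbot}.
However, many different two-ports give the same admittance \eqref{eq:terminate}.
We shall choose one whose ports are almost decoupled on a long segment of the real axis, so that the no-gain property is no obstacle there.

\section{Synthesis by all-pass decoupling}\label{sec:method}

We first express the absence of transformers as a property of quadratic forms.
We then realize, in turn, narrow bands of modes, low-pass admittances and arbitrary positive-real functions.

\subsection{Dominant forms and balanced networks}

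A quadratic form is \emph{dominant} if it is a nonnegative combination of terms $z_i^2$ and $(z_i\pm z_j)^2$.
A form whose matrix satisfies $q_{ii}\ge\sum_{j\ne i}|q_{ij}|$ is dominant, with no more terms than nonzero entries.

\begin{definition}\label{def:deficit}
A family $y(s;\vv)$ of quadratic forms is \emph{realizable with $N$ terms} if
\[
y(s;\vv)=\min_{\zv}\big[\,s\,\mathcal C(\vv,\zv)+s^{-1}\mathcal K(\vv,\zv)\,\big]\qquad\text{for all }s>0,
\]
where $\mathcal C$ and $\mathcal K$ are dominant and have at most $N$ terms in total.
It has \emph{deficit $c$ with $N$ terms} if $y(s;\vv)+sc\,(v_1^2+v_2^2)$ is realizable with $N$ terms.
\end{definition}

When families are added, their deficits and their numbers of terms add.
The next lemma is the classical balanced realization of dominant matrices; compare \cite{SW,Gremban}.

\begin{lemma}\label{lem:balanced}
If $y$ is realizable with $N$ terms and the function \eqref{eq:terminate} is nonzero, then that function is the admittance of an RLC network with at most one resistor and at most $2N$ reactive elements.
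\end{lemma}

\begin{proof}
Consider the form $s\,\mathcal C+s^{-1}\mathcal K+v_2^2$, and write $z_i$ for any of its variables, including $v_1$ and $v_2$.
Create two nodes $i^+,i^-$ for each variable, and let the nodes of $v_1$ be the terminals.
For a term $w(s)z_i^2$, join $i^+$ to $i^-$ by the admittance $w(s)$.
For a term $w(s)(z_i-\epsilon z_j)^2$ with $\epsilon=\pm1$, join $i^+$ to $j^{\epsilon}$ and $i^-$ to $j^{-\epsilon}$, each by the admittance $2w(s)$.

The energy in \eqref{eq:dirichlet} is convex.
Both it and the boundary values are invariant under $\phi(i^\pm)\mapsto-\phi(i^\mp)$.
The minimum is therefore attained at potentials $\phi(i^\pm)=\pm z_i/2$, where the energy equals the given form.
Components that do not contain the terminals are discarded.
\end{proof}

\begin{lemma}\label{lem:mode}
For $\omega>0$, the mode $(av_1+bv_2)^2s/(s^2+\omega^2)$ has deficit
\[
\omega^{-2}\min(|a|,|b|)\cdot\big||a|-|b|\big|
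\]
with at most four terms.
This deficit is at most $|ab|/\omega^2$, and also at most $|a^2-b^2|/\omega^2$.
\end{lemma}

\begin{proof}
By symmetry we may assume $|a|\le b$ and $b>0$.
For every real $\ell$,
\begin{equation}\label{eq:series}
\ell^2\frac{s}{s^2+\omega^2}=\min_x\Big[\frac{(x-\ell)^2}{s}+\frac{s\,x^2}{\omega^2}\Big].
\end{equation}
Take $\ell=av_1+bv_2$ and substitute $x=bz+av_1$.
Then $(x-\ell)^2=b^2(z-v_2)^2$, and
\[
x^2+|a|(b-|a|)\,v_1^2=|a|b\,(z\pm v_1)^2+b(b-|a|)\,z^2 ,
\]
where the sign is that of $a$.
Both forms are dominant.
\end{proof}

Thus the two-port \eqref{eq:modes} needs no transformers once its modes have total deficit at most $\min(C_1,C_2)$.
The deficits given by Lemma~\ref{lem:mode} are usually far too large for this.

\subsection{Narrow bands of modes}

Modes with nearly equal frequencies can be realized together with a much smaller deficit.
We change basis so that they form a sparse system of weakly coupled resonators, as in the coupling-matrix synthesis of narrow-band filters \cite{AW}.
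The impedance level may then change by a constant factor from one resonator to the next.
This replaces a transformer of large ratio, provided that the two ports attach to resonators that are far apart.
Condition \eqref{eq:moments} below ensures this.
The proof is given in Appendix~\ref{app:band}.

\begin{lemma}\label{lem:band}
Let $\av,\bv\in\R^m$, let $\nu,\omega_1,\dots,\omega_m>0$, and put $E=\diag(\nu^2/\omega_k^2-1)$.
Suppose that $\nrm E\le\frac1{16}$, that $\nrm\av,\nrm\bv\le A$, and that for some integer $q\ge3$,
\begin{equation}\label{eq:moments}
|\av^TE^j\bv|\le2^{-12q}A^2,\qquad 0\le j<2q .
\end{equation}
Then $\sum_{k=1}^m(a_kv_1+b_kv_2)^2s/(s^2+\omega_k^2)$ has deficit $2^{1-q}A^2/\nu^2$ with $O(m)$ terms.
\end{lemma}

\subsection{Low-pass admittances}

To absorb the remaining deficit we need $C_1,C_2>0$.
The following class of functions guarantees this.

\begin{definition}\label{def:lowpass}
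Let $\Lambda\ge2$, let $Y$ be positive-real of degree at most $\Lambda$, and write $h(\omega)=\Ev Y(i\omega)$.
We call $Y$ \emph{$\Lambda$-low-pass} if
\begin{itemize}
\item[(i)] $Y(0)=1$, and $|h(\omega)-1|\le\Lambda\omega^2$ for $|\omega|\le1/\Lambda$;
\item[(ii)] at infinity, $Y(s)=C_1s+M/s+O_Y(s^{-2})$ with $C_1\ge1/\Lambda$ and $M\le\Lambda$, and $\omega^4h(\omega)$ has a finite positive limit;
\item[(iii)] all finite zeros and poles of $\Ev Y$ have modulus at most $\Lambda$.
\end{itemize}
\end{definition}

We apply Darlington's method to $Y$ and insert, in front of the resistor, the all-pass filter with transfer function
\begin{equation}\label{eq:allpass}
B=\frac{H_*}{H},\qquad H(s)=\prod_{l=-2g}^{g}(s+2^l)^r .
\end{equation}
Both $g$ and $r$ are of order $\log\Lambda$.
This leaves $Y$ unchanged and adds $O(\log^2\Lambda)$ modes.

For $2^{-2g}\le|s|\le2^g$ and away from the imaginary axis, the filter makes the coupling between the ports exponentially small in $r$.
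We split the modes in this range into narrow bands by a smooth partition of unity.
A contour integral then yields \eqref{eq:moments} for each band.
The modes outside this range have small deficits already by Lemma~\ref{lem:mode}.

\subsubsection*{Size guarantees}
The construction gives the following bound, proved in Appendix~\ref{app:lowpass}.

\begin{proposition}\label{prop:lowpass}
A $\Lambda$-low-pass function of degree $m$ is the admittance of an RLC network with one resistor and $O(m+\log^2\Lambda)$ reactive elements.
\end{proposition}

\subsection{General positive-real functions}

As in Miyata's method \cite{Miyata}, we decompose an impedance by splitting its real part.
Let $Z$ be reduced.
By scaling the frequency and the impedance we may assume that
\begin{equation}\label{eq:normal}
Z(1)=1,\qquad\text{and all poles and zeros of $Z$ lie in }\kappa^{-1/2}\le|s|\le\kappa^{1/2}.
\end{equation}
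With $\mu$ as in \eqref{eq:herglotz}, define
\begin{equation}\label{eq:split}
Z_1(s)=\int_\R\frac{s}{s^2+\omega^2}\,\frac{d\mu(\omega)}{1+\omega^6},\qquad
Z_2(s)=\int_\R\frac{s}{s^2+\omega^2}\,\frac{d\mu(\omega)}{1+\omega^{-6}} .
\end{equation}
Then $Z=Z_1+Z_2$.
The next lemma is proved in Appendix~\ref{app:split}.

\begin{lemma}\label{lem:split}
Let $Z$ be reduced, of degree $n\ge1$, and satisfy \eqref{eq:normal}.
Then $Z(0)/Z_1$ has degree at most $n+3$ and is $\Lambda$-low-pass with $\Lambda=10^6(100\,n\kappa)^6$.
\end{lemma}

\subsubsection*{Size guarantees}
We can now state the main result.

\begin{theorem}\label{thm:upper}
Every positive-real function of degree $n\ge1$ and spread $\kappa$ is the impedance of an RLC network with at most two resistors and $O(n+\log^2\kappa)$ reactive elements.
\end{theorem}

\begin{proof}
At the cost of at most $n$ reactive elements, we may assume that $Z$ is reduced.
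If it is constant, one resistor suffices.
Otherwise normalize it as in \eqref{eq:normal}.
By Lemma~\ref{lem:split} and Proposition~\ref{prop:lowpass}, $Z_1$ is realized with one resistor and $O(n+\log^2(2n\kappa))=O(n+\log^2\kappa)$ reactive elements.

The function $Z(1/s)$ also satisfies \eqref{eq:normal}.
The substitution $\omega\mapsto1/\omega$ shows that its first part in \eqref{eq:split} is $Z_2(1/s)$, which thus has a realization of the same order of size.
Interchanging inductors and capacitors gives a realization of $Z_2$.
We connect the two networks in series.
\end{proof}

\begin{remark}
By \cite[Theorem 4]{Hughes17}, every RLC realization of a biquadratic minimum function has at least two resistors.
The number of resistors in Theorem~\ref{thm:upper} is therefore the least possible.
\end{remark}

\section{Functions with a large spread}\label{sec:lower}

A network has at least as many reactive elements as the degree of its impedance, so the term $n$ in Theorem~\ref{thm:upper} is necessary.
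A simple example shows that the second term is necessary as well.
For an integer $R\ge1$ and $T>1$, let
\begin{equation}\label{eq:stair}
Z_{R,T}(s)=\prod_{j=1}^R\frac{1+s/T^{2j-1}}{1+s/T^{2j}} .
\end{equation}
Its zeros and poles are negative and interlace, so it is positive-real.
It is reduced, with degree $R$ and spread $T^{2R-1}$.
For large $T$ it is close to each of the $R+1$ values $1,T,\dots,T^R$ on a wide range of frequencies.
With only $R$ resistors, one of these values is far from every resistance in the network.
The reactive elements must then act as a wide-band transformer of large ratio.
Appendix~\ref{app:lower} turns this into the following bound.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ with the following property.
For every $R\ge1$ and all $T\ge T_0(R)$, an RLC network with at most $R$ resistors and impedance $Z_{R,T}$ has at least $c\,R^{-3}\log^2\kappa$ reactive elements, where $\kappa=T^{2R-1}$.
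\end{theorem}

Let $N_R(n,\kappa)$ be the least $N$ such that every positive-real function of degree at most $n$ and spread at most $\kappa$ has a realization with at most $R$ resistors and $N$ reactive elements.

\begin{corollary}
Fix $R\ge2$.
For all $n\ge R$ and $\kappa\ge2$, the ratio $N_R(n,\kappa)/(n+\log^2\kappa)$ lies between two positive constants that depend only on $R$.
\end{corollary}

\begin{proof}
The upper bound is Theorem~\ref{thm:upper}.
Placing $n$ zeros and $n$ poles alternately in $[-2,-1]$ shows that $N_R(n,\kappa)\ge n$, which suffices for bounded $\kappa$.
For large $\kappa$, combine this with Theorem~\ref{thm:lower}.
\end{proof}

\section{Discussion and summary}\label{sec:discussion}

We have shown that, with a fixed number of resistors, the worst-case size of an exact transformerless realization has order $n+\log^2\kappa$.
Three points about this result deserve comment.

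\paragraph{The linear regime}
If $\log\kappa=O(\sqrt n)$, our networks have $O(n)$ elements.
This order is optimal even when transformers and arbitrarily many resistors are allowed.
For example, let $Z$ be reduced and a ratio of integer polynomials whose coefficients have at most $b$ bits.
Cauchy's root bound gives $\kappa\le(2^b+1)^2$, so $O(n+b^2)$ elements suffice.

\paragraph{Constants and mechanical networks}
By the analogy of \cite{Smith}, Theorem~\ref{thm:upper} also gives mechanical networks with two dampers and $O(n+\log^2\kappa)$ springs and inerters.
We have not optimized the constants, and the one multiplying $\log^2\kappa$ is very large.
We also do not bound the ratios of the element values.
In low degree the classical networks remain much smaller.

\paragraph{Unboundedly many resistors}
Theorem~\ref{thm:lower} depends on the restriction on the resistors, since $Z_{R,T}$ has a Foster realization with $R+1$ resistors and $R$ inductors.
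We do not settle whether $O(n)$ elements suffice for every spread when the number of resistors may grow with $n$.

\appendix

\section{Proof of Lemma \ref{lem:band}}\label{app:band}

Put $\tau=2^{-q}A$.
If $\min(\nrm\av,\nrm\bv)\le2\tau$, we could treat the modes separately by Lemma~\ref{lem:mode}, at a total deficit of $\sum_k|a_kb_k|/\omega_k^2$.
We do so when $\min(\nrm\av,\nrm\bv)\le\frac32\tau$.
In that case the deficit is at most $\frac{17}{16}\cdot\frac32\,\tau A/\nu^2\le2\tau A/\nu^2$, as required.
Assume from now on that $\nrm\av,\nrm\bv>\frac32\tau$.

By \eqref{eq:series}, the sum of the modes equals
\begin{equation}\label{eq:block}
\min_{\xv\in\R^m}\Big[\,\frac1s\,\nrm{\xv-\av v_1-\bv v_2}^2+\frac{s}{\nu^2}\,\xv^T(I+E)\xv\,\Big].
\end{equation}
We choose an orthonormal basis in which $E$ is sparse, and then scale the coordinates so that both forms become dominant.

\paragraph{A chain starting at the first port}
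Run the Lanczos process \cite{Parlett} for $E$, starting from $\ev_0=\av/\nrm\av$.
It produces orthonormal vectors $\ev_j$ and numbers $0\le\beta_j\le\frac1{16}$ with
\[
E\ev_j=\beta_j\ev_{j-1}+\alpha_j\ev_j+\beta_{j+1}\ev_{j+1},\qquad\beta_0=0 .
\]
It terminates when some $\beta_{j+1}$ vanishes.
Put $\gamma_j=8\beta_j\le\frac12$ and $w_j=\nrm\av\gamma_1\cdots\gamma_j$.
Let $k$ be the first index with $w_k\le\tau^2/A=2^{-2q}A$.
Then $1\le k\le2q$, and $\ev_0,\dots,\ev_{k-1}$ are defined.
Let $V$ be their span.

For $j<k$ we have $\pi_j(E)\av=8^{-j}w_j\ev_j$, where $\pi_j$ is a monic polynomial of degree $j$ with roots in $[-\frac1{16},\frac1{16}]$.
The absolute values of its coefficients sum to at most $2^j$.
Hence \eqref{eq:moments} and $w_j>2^{-2q}A$ give $|\ev_j^T\bv|\le16^j\,2^{-10q}A$.
Write $\bv=\bv'+\bv''$ with $\bv'\perp V$ and $\bv''\in V$.
Summing over $j<k\le2q$ yields
\begin{equation}\label{eq:bsmall}
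\sum_{j<k}|\ev_j^T\bv''|\le2^{-2q}A\le\tau/8 .
\end{equation}
In particular, $U=\nrm{\bv'}$ satisfies $\tau\le U\le A$.

\paragraph{Completing the basis}
Let $P$ be the orthogonal projection onto $V^\perp$.
Choose an orthonormal basis $\fv_1,\fv_2,\dots$ of $V^\perp$ successively, so that
\[
\fv_1=\bv'/U,\qquad PE\ev_{k-1}\in\operatorname{span}(\fv_1,\fv_2),\qquad PE\fv_i\in\operatorname{span}(\fv_1,\dots,\fv_{i+2}).
\]
Vectors with index above $\dim V^\perp$ are omitted.
Since $E$ is symmetric, its matrix is tridiagonal on the $\ev_j$ and pentadiagonal on the $\fv_i$.
The only other nonzero entries join $\ev_{k-1}$ to $\fv_1$ and $\fv_2$, and they are at most $\beta_k$ in absolute value.

\paragraph{The scaling}
For $0\le j\le k$, define
\[
u_j=\max\big(w_j,\ U\gamma_{j+1}\cdots\gamma_k,\ \tau\big).
\]
Since $w_k\le\tau\le U$, we have $u_k=U$.
Since $U\gamma_1\cdots\gamma_k=Uw_k/\nrm\av\le\tau$, we have $u_0=\nrm\av$.
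Each of the three sequences in the maximum satisfies the following inequalities, and so their maximum does too:
\begin{equation}\label{eq:neighbours}
\gamma_{j+1}u_{j+1}\le u_j,\qquad\gamma_{j+1}u_j\le u_{j+1}.
\end{equation}
Give $\ev_j$ the weight $u_j$ for $j<k$, and give every $\fv_i$ the weight $U$.

From now on, let $i,j$ index the whole basis, let $u_i\in[\tau,A]$ be the weights, and let $E_{ij}$ be the entries of $E$ in this basis.
By \eqref{eq:neighbours}, $|E_{ij}|u_j\le u_i/8$ whenever $i\ne j$ and one of the two vectors lies in $V$.
If both lie in $V^\perp$, then $|E_{ij}|u_j\le u_i/16$.
A basis vector in $V$ has at most three neighbors.
One in $V^\perp$ has at most four neighbors in $V^\perp$ and one in $V$.
Therefore
\begin{equation}\label{eq:rows}
\sum_{j\ne i}|E_{ij}|u_j\le\tfrac38\,u_i\qquad\text{for all }i .
\end{equation}

\paragraph{Dominance}
In \eqref{eq:block}, write the coordinates of $\xv-\bv''v_2$ as $u_iz_i$.
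The first form becomes a sum of terms $u_i^2z_i^2$, except that $\ev_0$ contributes $\nrm\av^2(z_i-v_1)^2$ and $\fv_1$ contributes $U^2(z_i-v_2)^2$.
It is dominant.

Let $p_i$ be the coordinates of $(I+E)\bv''$.
The second form, without its factor $s/\nu^2$, becomes
\[
\sum_{i,j}(\delta_{ij}+E_{ij})u_iu_jz_iz_j+2v_2\sum_ip_iu_iz_i+\bv''^T(I+E)\bv''\,v_2^2 .
\]
A column of $E$ indexed by a vector of $V$ has at most four nonzero entries, so \eqref{eq:bsmall} gives $\sum_i|p_i|\le\tau/4$.
In the row of $z_i$, the diagonal entry is at least $\frac{15}{16}u_i^2$.
By \eqref{eq:rows}, the other entries sum in absolute value to at most $(\frac38+\frac14)u_i^2$.
In the row of $v_2$, the diagonal entry is nonnegative and the other entries sum in absolute value to at most $\tau A/4$.
Adding $2\tau A(v_1^2+v_2^2)$ thus makes the form dominant.
Both forms have $O(m)$ nonzero entries, which proves the lemma. \qed

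\section{Realization of low-pass admittances}\label{app:lowpass}

The proof of Proposition~\ref{prop:lowpass} uses two auxiliary lemmas.
Throughout, $Y$ is $\Lambda$-low-pass of degree $m\le\Lambda$, and
\[
g=\max\big(g_0,\lceil4\log_2\Lambda\rceil\big),\qquad\Omega=2^g\ge\Lambda^4,\qquad r=3000Kg .
\]
The absolute integer $K$ is fixed in \eqref{eq:deriv} below, and $g_0$ is a sufficiently large absolute constant.
The functions $H$ and $B$ are those of \eqref{eq:allpass}.

Write $Y=C_1s+Y_\ell+Y_0$, where $Y_\ell$ collects the poles on the finite imaginary axis.
The form $Y_\ell(s)v_1^2$ is a sum of modes with $b=0$, so by Lemma~\ref{lem:mode} it is realizable with $O(m)$ terms.
The function $Y_0$ is analytic for $\re s\ge0$, vanishes at infinity, and has real part $h$ on the axis.
Thus
\begin{equation}\label{eq:Y0}
Y_0(s)=\frac1\pi\int_\R\frac{h(\omega)\,d\omega}{s-i\omega},\qquad
\frac1\pi\int_\R h=\lim_{s\to\infty}sY_0(s)\le M\le\Lambda .
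\end{equation}

The first lemma is Darlington's construction, with the estimates that we need.

\begin{lemma}\label{lem:darlington}
There are $O(m+g^2)$ modes $(a_k,b_k,\omega_k)$, with $0=\omega_0<\omega_1<\cdots$, and a number $C_2\ge1/(6r\Omega)$ such that the functions
\[
y_{11}=\sum_k\frac{a_k^2\,s}{s^2+\omega_k^2},\qquad
y_{12}=\sum_k\frac{a_kb_k\,s}{s^2+\omega_k^2},\qquad
y_{22}=C_2s+\sum_k\frac{b_k^2\,s}{s^2+\omega_k^2}
\]
satisfy $Y_0=y_{11}-y_{12}^2/(1+y_{22})$.
Moreover,
\begin{equation}\label{eq:masses}
a_k^2=h(\omega_k)\,b_k^2,\qquad\sum_ka_k^2\le\Lambda,\qquad
\sum_k\frac{b_k^2\,\sigma}{\sigma^2+\omega_k^2}\le1\quad\text{for }\sigma\in\{\Omega^{-2},\Omega\},
\end{equation}
and
\begin{equation}\label{eq:y12}
|y_{12}(s)|\le2\sqrt{\frac{\Lambda}{\re s}}\ \frac{|B(s)|}{1-|B(s)|},\qquad\re s>0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $D$ be the denominator of $Y_0$, which is Hurwitz.
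By spectral factorization, $\Ev Y=\Ev Y_0=ff_*/(DD_*)$ with $f=f_0f_1$, where $f_1$ is Hurwitz and $f_0$ has only imaginary roots.
There is no cancellation in this fraction.
Since $h(0)=1$, the polynomial $f_0$ is even.
By Definition~\ref{def:lowpass}, $\deg f=\deg D-2$, and the roots of $D$ and $f$ have modulus at most $\Lambda$.
Put
\[
\Delta=Df_1H^2,\qquad N=f_0f_1f_{1*}HH_* .
\]
Then $\Delta$ is Hurwitz, $N$ is even, $N^2/(\Delta\Delta_*)=\Ev Y$, and $\deg\Delta=\deg N+2$.
In particular $\deg\Delta$ is even, and it is $O(m+g^2)$.

Let $\Delta_e$ and $\Delta_o$ be the even and odd parts of $\Delta$, and define
\[
y_{22}=\Delta_e/\Delta_o,\qquad y_{12}=N/\Delta_o .
\]
Since $\Delta$ is Hurwitz, $\Delta_e$ and $\Delta_o$ are coprime and $y_{22}$ is a reactance function \cite{Guillemin}.
Its Foster expansion defines $C_2$, $b_k>0$ and $\omega_k$.
The number $1/C_2$ is minus the sum of the roots of $\Delta$, which is at most $2m\Lambda+4r\Omega\le6r\Omega$.

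The function $y_{12}$ is odd and vanishes at infinity.
It therefore has the stated expansion, with $a_k=b_kN(i\omega_k)/\Delta_e(i\omega_k)$.
As $\Delta=\Delta_*=\Delta_e$ at $i\omega_k$, this gives $a_k^2=h(\omega_k)b_k^2$.

Now define $y_{11}$ by the stated sum and consider
\[
W=y_{11}-\frac{y_{12}^2}{1+y_{22}}=y_{11}-\frac{N^2}{\Delta_o\Delta}.
\]
The residues at the roots of $\Delta_o$ cancel, so $W$ is analytic for $\re s\ge0$.
It vanishes at infinity, and $\Ev W=N^2/(\Delta\Delta_*)$.
Hence $W=Y_0$.
The last fraction decays as $s^{-3}$, so $\sum_ka_k^2=\lim sY_0(s)\le\Lambda$.
For $\sigma\in\{\Omega^{-2},\Omega\}$ we have $\Delta(-\sigma)=0$, and thus $y_{22}(\sigma)=1$.
This proves \eqref{eq:masses}.

Finally, write
\[
y_{12}=\frac{2\,tB}{1-\Delta_*/\Delta},\qquad t=\frac{f_0f_{1*}}{D}.
\]
In the right half-plane, $|\Delta_*/\Delta|\le|B|^2\le|B|$.
The function $|t|^2$ is bounded and subharmonic there, with boundary values $h$.
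By \eqref{eq:Y0}, $|t(s)|^2\le\re Y_0(s)\le\Lambda/\re s$, and \eqref{eq:y12} follows.
\end{proof}

Next we define the partition of unity.
Put $\theta=2^{1/100}$ and $p=100g$.
Let $\psi$ be the convolution of the indicator of $[1,\infty)$ with $p+2$ uniform densities on $[0,\frac{\theta-1}{p+2}]$.
Then $\psi$ is nondecreasing and of class $C^{p+1}$.
It vanishes on $(-\infty,1]$, equals $1$ on $[\theta,\infty)$, and satisfies $|\psi^{(l)}|\le\big(\frac{2(p+2)}{\theta-1}\big)^l$ for $l\le p+1$.
The nonnegative functions
\[
\chi_{\rm lo}(\omega)=1-\psi(\Omega^2\omega),\qquad
\chi_\nu(\omega)=\psi\Big(\frac\omega\nu\Big)-\psi\Big(\frac{\omega}{\theta\nu}\Big),\qquad
\chi_{\rm hi}(\omega)=\psi\Big(\frac\omega\Omega\Big)
\]
sum to $1$, where $\nu$ runs over the $300g$ powers of $\theta$ in $[\Omega^{-2},\Omega)$.
Each $\chi_\nu$ is supported in $[\nu,\theta^2\nu]$, and at most two of the functions are nonzero at any point.

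\begin{lemma}\label{lem:decouple}
For each such $\nu$ and every integer $j\ge0$,
\[
\Big|\sum_ka_kb_k\,\chi_\nu(\omega_k)\Big(\frac{\nu^2}{\omega_k^2}-1\Big)^j\Big|\le2^{-84g},
\]
where the sum is over the modes with $\chi_\nu(\omega_k)\ne0$.
\end{lemma}

\begin{proof}
Let $\varphi(\omega)=\chi_\nu(\omega)(\nu^2/\omega^2-1)^j$.
The second factor is analytic and bounded by $1$ within complex distance $\nu/10$ of $[\nu,\theta^2\nu]$.
By Cauchy's estimates and Leibniz's rule, there is an absolute integer $K\ge1$ such that
\begin{equation}\label{eq:deriv}
|\varphi^{(l)}|\le(Kp/\nu)^l,\qquad0\le l\le p+1 .
\end{equation}
We use an almost analytic extension, as in \cite[Section 3.1]{Hormander}.
On the strip $|x|\le d=\nu/(10K)$, put
\[
\Phi(x+i\omega)=\sum_{l=0}^p\varphi^{(l)}(\omega)\frac{(-ix)^l}{l!},\qquad\text{so that}\qquad
\bar\partial\Phi=\frac i2\,\varphi^{(p+1)}(\omega)\frac{(-ix)^p}{p!}.
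\]
By \eqref{eq:deriv} and $p!\ge(p/e)^p$,
\begin{equation}\label{eq:Phi}
|\Phi|\le e^{p/10},\qquad|\bar\partial\Phi|\le\frac{Kp}{\nu}\,2^{-p}\Big(\frac xd\Big)^2 .
\end{equation}

Let $s=x+i\omega$ with $0<x\le d$ and $\nu\le\omega\le\theta^2\nu$.
Let $\sigma$ be the largest power of $2$ not exceeding $\nu$.
Then
\[
\Big|\frac{\sigma-s}{\sigma+s}\Big|^2=1-\frac{4\sigma x}{|\sigma+s|^2}\le1-\frac{2x}{3\nu}.
\]
This factor occurs $r$ times in $B$, and the other factors have modulus at most $1$.
Hence $|B(s)|\le e^{-rx/(3\nu)}$ and $1-|B(s)|\ge x/(4\nu)$.
Since $\sqrt{\Lambda/\nu}\le\Omega^2$, the bound \eqref{eq:y12} gives
\begin{equation}\label{eq:y12local}
|y_{12}(x+i\omega)|\le8\,\Omega^2\Big(\frac\nu x\Big)^2e^{-r|x|/(3\nu)} .
\end{equation}
As $y_{12}$ is real and odd, the same bound holds for $-d\le x<0$.

The residue of $y_{12}$ at $i\omega_k\neq0$ is $a_kb_k/2$.
The Cauchy--Pompeiu formula on the strip therefore reads
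\[
\frac12\sum_ka_kb_k\varphi(\omega_k)=\frac1{2\pi i}\int_{|x|=d}y_{12}\Phi\,ds-\frac1\pi\iint_{|x|\le d}y_{12}\,\bar\partial\Phi\,dx\,d\omega .
\]
Both integrands vanish unless $\nu\le\omega\le\theta^2\nu$, and $\nu\le\Omega$.
By \eqref{eq:Phi} and \eqref{eq:y12local}, the first integral is $O(\Omega^3e^{p/10-r/(30K)})=O(\Omega^3e^{-90g})$.
The second is $O(\Omega^3p\,2^{-p})=O(g\,2^{-97g})$.
The claim follows when $g_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lowpass}]
Form the two-port \eqref{eq:modes} from $C_1$ and the data of Lemma~\ref{lem:darlington}, and add $Y_\ell(s)v_1^2$.
Its input admittance \eqref{eq:terminate} is $Y$.
By Lemma~\ref{lem:balanced}, it suffices to show that the modes have total deficit at most $\min(C_1,C_2)$, with $O(m+g^2)$ terms.

Since $h(0)=1$, the mode $k=0$ equals $b_0^2(v_1\pm v_2)^2/s$ and has no deficit.
Split every other mode into at most two pieces, by multiplying it by the values of the partition of unity at $\omega_k$.
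There are three kinds of pieces.

\emph{Low frequencies.}
The pieces weighted by $\chi_{\rm lo}$ have $\omega_k\le\theta\Omega^{-2}\le1/\Lambda$.
For them, $|a_k^2-b_k^2|\le\Lambda\omega_k^2b_k^2$ by \eqref{eq:masses} and Definition~\ref{def:lowpass}(i).
By Lemma~\ref{lem:mode} and \eqref{eq:masses} with $\sigma=\Omega^{-2}$, their total deficit is at most
\[
\Lambda\sum_{\omega_k\le\theta\Omega^{-2}}b_k^2\le4\Lambda\Omega^{-2}\le4\,\Omega^{-7/4}.
\]

\emph{High frequencies.}
The pieces weighted by $\chi_{\rm hi}$ have $\omega_k\ge\Omega$.
By Lemma~\ref{lem:mode}, the Cauchy--Schwarz inequality and \eqref{eq:masses} with $\sigma=\Omega$, their total deficit is at most
\[
\sum_{\omega_k\ge\Omega}\frac{|a_kb_k|}{\omega_k^2}\le\Big(\frac{\Lambda}{\Omega^2}\Big)^{1/2}\Big(\frac2\Omega\Big)^{1/2}\le2\,\Omega^{-11/8}.
\]

\emph{Narrow bands.}
For each $\nu$ whose band is nonempty, apply Lemma~\ref{lem:band} to the vectors with entries $a_k\sqrt{\chi_\nu(\omega_k)}$ and $b_k\sqrt{\chi_\nu(\omega_k)}$.
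Here $\nrm E\le1-\theta^{-4}<\frac1{16}$.
All the frequencies are at most $\theta\Omega$, so by \eqref{eq:masses} we may take $A^2=4\Omega$.
Lemma~\ref{lem:decouple} gives \eqref{eq:moments} with $q=7g$.
The band thus has deficit at most $2^{1-7g}\cdot4\Omega\cdot\Omega^4=8\,\Omega^{-2}$.

The total deficit is at most $4\Omega^{-7/4}+2\Omega^{-11/8}+2400g\,\Omega^{-2}$.
On the other hand,
\[
\min(C_1,C_2)\ge\frac1{6r\Omega}=\frac{1}{18000Kg\,\Omega},
\]
which is larger when $g_0$ is large enough.
The number of terms is proportional to the number of pieces, which is $O(m+g^2)=O(m+\log^2\Lambda)$.
\end{proof}

\section{Proof of Lemma \ref{lem:split}}\label{app:split}

Put $\lambda=100\,n\kappa$.
Factoring $Z$ into its $n$ zeros and $n$ poles and using \eqref{eq:normal}, we get
\begin{equation}\label{eq:flat}
\Big|\frac{Z(s)}{Z(0)}-1\Big|\le0.03\quad(|s|\le1/\lambda),\qquad
\Big|\frac{Z(s)}{Z(\infty)}-1\Big|\le0.03\quad(|s|\ge\lambda).
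\end{equation}
By \eqref{eq:herglotz}, $\sigma Z(\sigma)$ increases and $Z(\sigma)/\sigma$ decreases for $\sigma>0$.
Since $Z(1)=1$, both $Z(1/\lambda)$ and $Z(\lambda)$ lie in $[1/\lambda,\lambda]$.
Hence $Z(0)$ and $Z(\infty)$ lie in $[1/(2\lambda),2\lambda]$.

Let $F=\Ev Z/(1-s^6)$.
Partial fractions show that $Z_1$ is rational and positive-real, with $\Ev Z_1=F$ and $Z_1(0)=Z(0)$.
Its denominator divides that of $Z$ multiplied by the cubic Hurwitz factor of $1-s^6$.
Thus $Z_1$ has degree at most $n+3$, and it is analytic for $|s|\le1/\lambda$ and for $|s|\ge\lambda$.

Let $m_j=\int\omega^j(1+\omega^6)^{-1}d\mu$, which is finite for $j=0,2,4$.
The expansion of $Z_1$ at infinity begins with $m_0/s-m_2/s^3$.
We have $\int(1+\omega^2)^{-1}d\mu=Z(1)=1$ and $(1+\omega^2)^2\le3(1+\omega^6)$, so $m_0+m_2\le3$.
Integrating only over $|\omega|\le1/\lambda$ and using \eqref{eq:flat} gives $m_0\ge Z(0)/(2\lambda)\ge1/(4\lambda^2)$.

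Next we bound $Z_1$ on full neighborhoods of $0$ and $\infty$.
For $\re s>0$ we have $|Z_1(s)|\le m_0/\re s$, and for $\re s<0$ we have $Z_1(s)=2F(s)-Z_1(-s)$.
On each circle $|s|=\rho$ with $\rho\in\{1/\lambda,\lambda\}$, \eqref{eq:flat} gives $|F|\le3\lambda$.
On these circles,
\[
|1+s^2/\rho^2|=|1+\rho^2/s^2|=2|\re s|/\rho,\qquad\text{and}\qquad\frac{2|\re s|}{\rho}\,|Z_1(s)|\le18\lambda .
\]
Apply the maximum principle to $(1+\lambda^2s^2)Z_1$ inside the small circle and to $(1+\lambda^2/s^2)Z_1$ outside the large one.
This gives $|Z_1|\le24\lambda$ for $|s|\le1/(2\lambda)$ and for $|s|\ge2\lambda$.
By Cauchy's estimates,
\[
|Z_1(s)-Z(0)|\le96\lambda^2|s|\quad\Big(|s|\le\frac1{4\lambda}\Big),\qquad
\Big|Z_1(s)-\frac{m_0}s\Big|\le\frac{192\lambda^3}{|s|^2}\quad(|s|\ge4\lambda).
\]
Consequently $|Z_1(s)|\ge Z(0)/2$ for $|s|\le1/(384\lambda^3)$, and $Z_1(s)\ne0$ for finite $|s|>768\lambda^5$.

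Now let $Y=Z(0)/Z_1$, so that $\Ev Y=Z(0)F/(Z_1Z_{1*})$.
We check the three conditions of Definition~\ref{def:lowpass} with $\Lambda=10^6\lambda^6$.

On $|s|\le1/(384\lambda^3)$, the function $\Ev Y$ is analytic, even, bounded by $5$, and equal to $1$ at $0$.
Schwarz's lemma gives $|h(\omega)-1|\le6(384\lambda^3)^2\omega^2\le\Lambda\omega^2$ there, which is (i).

At infinity, $C_1=Z(0)/m_0\ge1/(6\lambda)$ and $M=Z(0)m_2/m_0^2\le96\lambda^5$.
Also $\omega^4h(\omega)\to Z(0)Z(\infty)/m_0^2>0$.
This is (ii).

For finite $|s|>768\lambda^5$, the functions $F$, $Z_1$ and $Z_{1*}$ are finite and nonzero, which is (iii). \qed

\section{Proof of Theorem \ref{thm:lower}}\label{app:lower}

We first bound how much a rational function can differ between the real and the imaginary axis.

\begin{lemma}\label{lem:log}
There is an absolute constant $C$ such that every nonzero rational function $t$ of degree at most $N$ satisfies
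\[
\int_0^\infty\big|\log|t(i\omega)|-\log|t(\omega)|\big|\,\frac{d\omega}\omega\le CN .
\]
\end{lemma}

\begin{proof}
By the triangle inequality it suffices to bound the integral for $t(s)=s-z$, uniformly in $z$.
For $z=0$ it vanishes, and otherwise we may scale so that $|z|=1$.
For $\omega\notin[\frac12,2]$ the difference of the logarithms is $O(\min(\omega,1/\omega))$.
For $\omega\in[\frac12,2]$, both $|i\omega-z|$ and $|\omega-z|$ lie between $|\omega-1|$ and $3$.
So the logarithms have an integrable bound that does not depend on $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that a network with at most $R$ resistors and $N$ reactive elements has impedance \eqref{eq:stair}.
One of the $R+1$ disjoint intervals $(T^{j-1/2},T^{j+1/2})$, $0\le j\le R$, contains none of the resistances.
Fix this $j$, and scale the elements so that the impedance becomes $Z(s)=T^{-j}Z_{R,T}(T^{2j+1/2}s)$.
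Every resistance $\rho$ now satisfies $\rho\le T^{-1/2}$ or $\rho\ge T^{1/2}$.
If $T$ is large in terms of $R$, then
\[
|Z(s)-1|\le\tfrac12\qquad\text{for }T^{-1/4}\le|s|\le T^{1/4}.
\]

Drive the network with a unit current.
For a resistor $e$ with resistance $\rho_e$ and current $I_e(s)$, put $t_e=\sqrt{\rho_e}\,I_e$.
By Kirchhoff's spanning-tree formulas, $I_e$ is a ratio of two polynomials that are affine in each edge admittance.
Hence $t_e$ has degree at most $N$.

Let $J=[T^{-1/4},T^{1/4}]$.
At a real point $s=\omega\in J$, the no-gain property gives $|I_e|\le1$ and $\rho_e|I_e|\le Z\le2$.
Therefore
\[
|t_e(\omega)|\le\min\big(\sqrt{\rho_e},\,2/\sqrt{\rho_e}\big)\le2\,T^{-1/4}.
\]
On the imaginary axis, all the power is dissipated in the resistors.
Thus, for all but finitely many $\omega\in J$,
\[
\sum_e|t_e(i\omega)|^2=\re Z(i\omega)\ge\tfrac12 .
\]
The interval $J$ has measure $\frac12\log T$ with respect to $d\omega/\omega$.
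So some resistor satisfies $|t_e(i\omega)|\ge(2R)^{-1/2}$ on a subset of $J$ of measure at least $(\log T)/(2R)$.
Lemma~\ref{lem:log} applied to this $t_e$ gives
\[
CN\ge\frac{\log T}{2R}\Big(\frac{\log T}4-\log\big(2\sqrt{2R}\big)\Big)\ge\frac{\log^2T}{16R}
\]
for large $T$.
Since $\log\kappa\le2R\log T$, we conclude that $N\ge\log^2\kappa/(64\,CR^3)$.
\end{proof}

\end{document}
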